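\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\title{The generalized Hodge conjecture and the Chow groups of the powers of a hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{rmk}[tm]{Remark}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{defi}[tm]{Definition}

\newcommand\Q{{\mathbb Q}}
\newcommand\C{{\mathbb C}}
\newcommand\pn[1]{{\mathbb P}^{#1}}
\newcommand\cone{\operatorname{Cone}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\fine{{\hspace*{\fill}$\Box$}}

\begin{document}
\maketitle

\begin{abstract}
Voisin has conjectured that a suitably symmetrized exterior product of more than $p_g$ zero-cycles of degree zero vanishes. We formulate a version of this conjecture for very ample divisors in arbitrary smooth projective varieties, and for cycles of any dimension, and prove that it is equivalent to a statement in cohomology. As a consequence, the generalized Hodge conjecture implies Voisin's conjecture for all smooth hypersurfaces of projective space and for all projective K3 surfaces.
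\end{abstract}

\section{Introduction}
\label{intro}

The purpose of this paper is to reduce a conjecture of Voisin about rational equivalence on the powers of a hypersurface to a question about cohomology. There is no restriction on the degree, on the dimension or on the ambient variety.

De Cataldo and Migliorini \cite{dm} expressed the Chow groups of the Hilbert schemes of a surface $X$ in terms of those of the powers $X^N$, with their actions of the symmetric groups. This leaves open which isotypic components of $A_*(X^N)$ are nonzero. Hodge theory predicts an answer. Let $X$ be smooth and projective of dimension $n$, with $h^{i,0}(X)=0$ for $0<i<n$. Voisin \cite{vo94} conjectured that, for $N>p_g(X)$ and for all zero-cycles $z_1,\dots,z_N$ of degree zero,
\begin{equation}
\label{voisin}
\sum_{\sigma\in\Sigma_N}\sgn(\sigma)^{n+1}\,z_{\sigma(1)}\times\cdots\times z_{\sigma(N)}=0
\quad\hbox{in }A_0(X^N).
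\end{equation}
By Mumford's argument \cite{mu} the bound on $N$ cannot be lowered. For surfaces with $p_g=0$ this is Bloch's conjecture, a proof of which has recently been announced \cite{oai}. For $p_g>0$ it has been checked on special families; see for example Voisin \cite{vo94} and Laterveer \cite{la}.

There are two standard ways to deduce such a relation from a statement in cohomology. One requires the motive of $X$ to be finite-dimensional in the sense of Kimura \cite{ki}, which is not known for general hypersurfaces of large degree. The other is Voisin's method of spreading cycles over the linear system \cite{vo13,vo15}. She used it to treat the motive of a complete intersection, and the square of a Calabi-Yau hypersurface. To treat $X^N$ in this way, one needs $2N$ points to impose independent conditions on the linear system. For surfaces of large degree in $\pn3$ and $N=p_g+1$, the number $2N$ exceeds the dimension of the linear system.

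We remove this obstruction. Let $X$ be a smooth very ample divisor in any smooth projective variety $W$, and let $p=h^0(K_W+X)\geq1$. For a partition $\lambda$ we consider two properties. Property $(H_\lambda)$ says that certain Schur functors of the vanishing cohomology of $X$ are swept out by algebraic cycles. It is predicted by the generalized Hodge conjecture. Property $(B_\lambda)$ says that the same Schur functors of the motive with compact supports of $W\setminus X$ are divisible by the corresponding powers of the Lefschetz motive. Our main result is that $(H_\lambda)$ holds for all pairs $(W,X)$ with a given $p$ if and only if $(B_\lambda)$ does. In particular, the generalized Hodge conjecture implies:
\begin{itemize}
\item[(a)] the relation (\ref{voisin}) for $N>p$ and all zero-cycles on $X$ which vanish in $A_0(W)$; this is Voisin's conjecture if $W$ is rationally connected;
\item[(b)] the analogous relation for all zero-cycles on $W\setminus X$;
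\item[(c)] Voisin's conjecture for every projective K3 surface;
\item[(d)] for every smooth projective variety, the vanishing of all isotypic components, outside a fixed hook, of the groups of zero-cycles on its powers.
\end{itemize}
The equivalence is unconditional, but it falls short of a proof of Voisin's conjecture: we do not prove $(H_\lambda)$. For a given linear system, what remains to be found for (a) and (b) is one family of curves on a power of one explicit hypersurface.

The main tool is the replacement of $X\subset W$ by a hypersurface $Y\subset W\times\pn m$ which has degree $m+1$ on the second factor. As $m$ grows, $p$ stays the same, while the linear system separates more and more points. Hence the spreading method applies to $Y^N$. The complement of $Y$ degenerates to $(W\setminus X)\times{\mathbb G}_m^m$, and this carries the relation back to $X$. The spreading argument and the form of the hypothesis $(H_\lambda)$ come from \cite{vo13,vo15}; see also Vial \cite{vi}. Stratifying the incidence variety by linear bundles is a device of Fu, Laterveer and Vial \cite{flv}. The idea of transporting Schur-type relations from hypersurfaces by nearby cycles is due to Ayoub \cite{aycons}.

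The paper is arranged as follows. $\S$\ref{special} fixes the notation and introduces $Y$. $\S$\ref{review} collects what we need about motives. $\S$\ref{corr} describes the correspondences on the powers of the generic $Y$. In $\S$\ref{main} we prove the main results, Theorems \ref{maintm} and \ref{equiv}. The two steps are Propositions \ref{generic} and \ref{degen}. $\S$\ref{chow} derives (a)--(d) and returns to Hilbert schemes.

\section{Some special hypersurfaces}
\label{special}

Chow groups and motives have rational coefficients. Varieties are complex unless another field is named.

\subsection{Pairs and their vanishing cohomology}

A {\em pair} $(W,X)$ consists of a connected smooth projective variety $W$ of dimension $n+1\geq1$ and a smooth very ample divisor $X$. We set $L={\cal O}_W(X)$ and $U=W\setminus X$. The {\em genus} of the pair is
$$
p=h^0(W,K_W\otimes L),
$$
and we always assume that $p\geq1$. Let
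$$
V(X)=\ker\big(H^n(X,\Q)\to H^{n+2}(W,\Q)\big)
$$
be the vanishing cohomology. The intersection form is nondegenerate on it. Its classes of type $(n,0)$ are residues of sections of $K_W\otimes L$, so that $\dim V(X)^{n,0}\leq p$.

For a partition $\lambda$ we set
$$
c(\lambda)=\lambda_{p+1}+\lambda_{p+2}+\cdots ,
$$
the number of boxes below the $p$-th row. If $\mu\subseteq\lambda$, then
\begin{equation}
\label{boxes}
c(\mu)+|\lambda|-|\mu|\geq c(\lambda).
\end{equation}
Let $e^{(j)}_\lambda\in\Q[\Sigma_{|\lambda|}]$ be the central idempotent attached to $\lambda$ if $j$ is even, and to the transpose of $\lambda$ if $j$ is odd. For $|\mu|=r$ the group $\Sigma_r$ acts on $X^r$, and we define
$$
V_\mu(X)=e^{(n)}_\mu\,V(X)^{\otimes r}\subseteq H^{nr}(X^r,\Q)=H_{nr}(X^r,\Q).
$$
By the Koszul sign rule, this is a sum of copies of the Schur functor $S_\mu$ of the vector space $V(X)$.

\begin{defi}
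The pair $(W,X)$ satisfies $(H_\lambda)$ if the following holds for every $\mu\subseteq\lambda$, with $r=|\mu|$ and $c=c(\mu)$. There are a smooth projective variety $Z$, possibly disconnected, and a family of $c$-cycles $\Gamma\in A_{\dim Z+c}(Z\times X^r)$ such that $V_\mu(X)$ lies in the image of
$$
\Gamma_*:H_{nr-2c}(Z,\Q)\longrightarrow H_{nr}(X^r,\Q).
$$
\end{defi}

The condition is empty when $c=0$. Thus, for the column $\lambda=1^{p+1}$, it asks only for a family of curves on $X^{p+1}$ which sweeps out $\bigwedge^{p+1}V(X)$.

\begin{rmk}
\label{ghc}
{\rm The generalized Hodge conjecture \cite{gr} implies $(H_\lambda)$. Indeed, since $\dim V(X)^{n,0}\leq p$, the Hodge structure $V_\mu(X)$ has coniveau at least $c$. The conjecture places it in the Gysin image of $H^{nr-2c}(Z)$, for some smooth projective $Z$ of dimension $nr-c$ mapping to $X^r$. It also makes the inverse Lefschetz isomorphism $H_{nr-2c}(Z)\simeq H^{nr-2c}(Z)$ algebraic.}
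\end{rmk}

\subsection{The hypersurfaces $Y$}
\label{defy}

Fix $(W,L)$ and an integer $m\geq3$. Set
$$
P=W\times\pn m,\qquad L_m=L\boxtimes{\cal O}(m+1),\qquad E=H^0(P,L_m),\qquad d=n+m,
$$
and let $u:P\to\pn m$ be the projection. Let $Y\in|L_m|$ be smooth; it has dimension $d$. The line bundle $K_P\otimes L_m$ is the pull-back of $K_W\otimes L$, so that $(P,Y)$ is again a pair of genus $p$.

\begin{lm}
\label{hodge}
We have $\dim V(Y)^{d,0}=p$ and
$$
\dim V(Y)^{d-1,1}\geq\binom{2m+1}{m}-p\,(m+1)^2-h^0(W,\Omega^n_W\otimes L).
$$
\end{lm}
{\em Proof.} Consider the residue sequence
$$
H^{d+1}(P)\to H^{d+1}(P\setminus Y)\to V(Y)(-1)\to0 .
$$
Since $m\geq3$, the K\"unneth formula gives $H^{d+1,0}(P)=H^{d,1}(P)=0$. Therefore
$$
V(Y)^{d,0}\simeq H^0(K_P\otimes L_m),\qquad V(Y)^{d-1,1}\simeq H^1(\Omega^d_P(\log Y)).
$$
The first assertion follows. For the second we use
$$
0\to\Omega^d_P(\log Y)\to T_P\otimes K_P\otimes L_m\to(K_P\otimes L_m^2)|_Y\to0 .
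$$
The middle term has $h^0(\Omega_W^n\otimes L)+p\,(m^2+2m)$ independent sections. Since $K_W\otimes L^2$ has a nonzero section, the last term has at least $\binom{2m+1}{m}-p$.
\fine

\bigskip
Given $N$, we say that $m$ is {\em large} if $m\geq\max(3,2N)$ and the lower bound in Lemma \ref{hodge} is at least $N$. This excludes only finitely many $m$.

\begin{lm}
\label{separate}
Let $m\geq2N$ and let $x_1,\dots,x_N,y_1,\dots,y_N$ be geometric points of $P$. Assume that the $u(x_i)$ are distinct and that $(y_j)$ is not a permutation of $(x_i)$. Then, for some $i$, there is a section of $L_m$ which is nonzero at $x_i$ and vanishes at the other $2N-1$ points.
\end{lm}
{\em Proof.} Suppose that some $u(x_i)$ is different from all the $u(y_j)$. There is a product of $m+1$ linear forms which is nonzero at $u(x_i)$ and vanishes at the images of the other points. Multiply it by a section of $L$ which is nonzero at $x_i$.

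Otherwise we may renumber the $y_j$ so that $u(y_j)=u(x_j)$ for every $j$. Choose $i$ with $x_i\neq y_i$. These two points have different images in $W$, so some section of $L$ vanishes at $y_i$ and not at $x_i$. Multiply it by a product of linear forms which vanishes at $u(x_j)$ for $j\neq i$ and not at $u(x_i)$.
\fine

\bigskip
Fix a countable field $k\subset\C$ over which $W$ and $L$ are defined. A member of $|L_m|$ is {\em very general} if it has an equation whose coefficients are algebraically independent over $k$. We view $E$ as an affine space over $k$, with function field $K$. The {\em generic} hypersurface is the tautological one in $P_K$. A very general member is its base change along an embedding $K\subset\C$.

\section{Review of motives}
\label{review}

\subsection{Divisibility}

Let $F$ be a field of characteristic zero and let $DM(F)$ be Voevodsky's category of geometric motives \cite{voe}. It contains the covariant category of Chow motives as a full subcategory. Let $D_c\subseteq DM(F)$ be the thick subcategory generated by the motives $M(Z)(c)$, with $Z$ smooth and projective. Then $D_{c+1}\subseteq D_c$ and $D_a\otimes D_b\subseteq D_{a+b}$. Every object lies in some $D_c$, and $D_0$ is the category of effective motives. Membership in $D_c$ is preserved by field extensions. By transfer, it descends along algebraic ones.

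We write $A\equiv B$ if $A$ and $B$ are isomorphic in the Verdier quotient $D_0/D_1$. By the Gysin triangle, a dense open immersion of smooth varieties is an isomorphism in this quotient. Hence so is any birational morphism of smooth varieties.

There is an exact symmetric monoidal functor $w$, the weight complex, from $DM(F)$ to the bounded homotopy category of Chow motives. It is the identity on Chow motives; see \cite{bo} and \cite{ao}.

\begin{lm}
\label{weight}
If $A\in D_c$, then the identity of $w(A)$ factors, up to homotopy, through a complex whose terms are summands of motives $M(Z)(c)[2c]$. In particular, the complex $A_i(w(A))$ is exact for $i<c$.
\end{lm}
{\em Proof.} The objects with the first property form a thick subcategory containing the generators of $D_c$. Moreover $A_i(M(Z)(c)[2c])=A_{i-c}(Z)$.
\fine

\subsection{Schur functors}
\label{schur}

Let $A\to B\to C$ be a distinguished triangle in $DM(F)$. Then $S_\lambda B$ has a finite filtration, beginning with $S_\lambda A\to S_\lambda B$, whose graded pieces are sums of the objects $S_\mu A\otimes S_\nu C$, with Littlewood-Richardson multiplicities. See \cite{de}, $\S1$, \cite{gu} and \cite{ma}. Only partitions with $\mu\subseteq\lambda$ and $|\mu|+|\nu|=|\lambda|$ occur.

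\begin{defi}
Fix $p$. An object $A\in D_0$ satisfies $(B_\lambda)$ if $S_\mu A\in D_{c(\mu)}$ for every $\mu\subseteq\lambda$. A pair $(W,X)$ of genus $p$ satisfies $(B_\lambda)$ if the motive
$$
T(W,X):=\cone\big(M(X)\to M(W)\big)[-n-1]=M^c(U)[-n-1]
$$
does.
\end{defi}

Although $(B_\lambda)$ involves arbitrarily high Tate twists, it can be tested modulo the first one.

\begin{lm}
\label{birational}
If $A\equiv B$, then $A$ satisfies $(B_\lambda)$ if and only if $B$ does.
\end{lm}
{\em Proof.} We may assume that there is a morphism $A\to B$ whose cone $C$ is in $D_1$. Suppose that one of $A$ and $B$ satisfies $(B_\lambda)$. By induction on $|\lambda|$, both satisfy $(B_\mu)$ for $\mu\subsetneq\lambda$. The cone of $S_\lambda A\to S_\lambda B$ is a successive extension of objects $S_\mu A\otimes S_\nu C$ with $\mu\subsetneq\lambda$. Such an object lies in $D_{c(\mu)+|\nu|}$, which is contained in $D_{c(\lambda)}$ by (\ref{boxes}).
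\fine

\subsection{Nearby cycles}

We use the following results of Ayoub; see \cite{ay}, Chapter 3, and \cite{ayet}, $\S\S10$--$11$.

There is an exact symmetric monoidal functor $\Psi:DM(\C(t))\to DM(\C)$. It is the identity on constant motives, and it is not affected by a base change $t=s^e$.

Let ${\cal Z}$ be a {\em semistable model} of $Z/\C(t)$. By this we mean a smooth variety, projective over a neighborhood of $0\in{\mathbb A}^1$, whose generic fiber is $Z$ and whose special fiber $Z_0$ is a reduced divisor with simple normal crossings. Let $i$ and $j$ be the inclusions of $Z_0$ and of its complement. Let $\partial$ be the dual of the direct image of $i^*j_*\Q$ to a point. Then there is a monodromy triangle
\begin{equation}
\label{monodromy}
\Psi M(Z)(1)\longrightarrow\Psi M(Z)\longrightarrow\partial .
\end{equation}
The composition $sp:\Psi M(Z)\to\partial\to M(Z_0)$ is compatible with any morphism from ${\cal Z}$ to a fixed smooth projective variety.

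\begin{lm}
\label{psi}
The cone of $sp$ lies in $D_1$. Moreover $\Psi(D_c)\subseteq D_c$, so that $\Psi$ preserves $(B_\lambda)$.
\end{lm}
{\em Proof.} By localization, the cone of $\partial\to M(Z_0)$ is the cone of $M({\cal Z}\setminus Z_0)\to M({\cal Z})$. It therefore lies in $D_1$, and $\partial\in D_0$. If $\Psi M(Z)\in D_a$ with $a<0$, then (\ref{monodromy}) shows that $\Psi M(Z)\in D_{a+1}$. Hence $\Psi M(Z)\in D_0$. Using (\ref{monodromy}) once more, we obtain the first assertion.

By semistable reduction, $\Psi M(Z)\in D_0$ for every smooth projective $Z$. This gives the second assertion.
\fine

\section{Correspondences}
\label{corr}

In this section $Y\subset P_K$ is the generic hypersurface, $m\geq2N$, and all cycles are defined over $K$.

\subsection{The cycles on $Y^N\times Y^N$}

Let $\iota_i:Y^N\to Y^{i-1}\times P\times Y^{N-i}$ be the inclusion. Let $R\subset Y^N$ be the locus where $u(x_i)=u(x_j)$ for some $i\neq j$.

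\begin{lm}
\label{codim}
The codimension of $R$ in $Y^N$ is at least $m$.
\end{lm}
{\em Proof.} We may assume that $N=2$. The variety $P\times_{\pn m}P$ has dimension $2n+2+m$, and two distinct points impose independent conditions on $E$. Hence, away from the diagonal, $R$ has dimension at most $2n+m=2d-m$. The diagonal has dimension $d\leq 2d-m$.
\fine

\begin{pr}
\label{structure}
Every $\alpha\in A_{dN}(Y^N\times Y^N)={\rm End}(M(Y^N))$ can be written as
$$
\alpha=a+\beta+\sum_{i=1}^N\alpha_i\circ\iota_{i*},
$$
where $a\in\Q[\Sigma_N]$, the cycle $\beta$ is supported on $R\times Y^N$, and $\alpha_i$ is a correspondence from $Y^{i-1}\times P\times Y^{N-i}$ to $Y^N$.
\end{pr}
{\em Proof.} We work over $k$. Let $I\subseteq E\times P^{2N}$ be the scheme of the $(f,x,y)$ such that $f$ vanishes at all $2N$ points. Define $I_i$ in the same way, omitting the condition at $x_i$. Then $I$ is the zero scheme in $I_i$ of the section $f(x_i)$ of a line bundle. We obtain refined Gysin maps
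$$
g_i:A_*(I_i)\longrightarrow A_{*-1}(I).
$$
They commute with proper push-forward and with restriction to open sets (\cite{fu}, $\S2.3$).

Let $C_0\subseteq P^{2N}$ be the closed set where two of the $u(x_i)$ coincide, or $y$ is a permutation of $x$. Let $J\subseteq A_*(I)$ be generated by the images of the $g_i$ and by the cycles lying over $C_0$. We claim that, for every closed $C\subseteq P^{2N}$, the cycles lying over $C$ belong to $J$.

We argue by noetherian induction. We may assume that $C$ is integral and not contained in $C_0$. Apply Lemma \ref{separate} at its generic point. We find an index $i$ and a dense open set $C'\subseteq C$ such that $I_i|_{C'}$ is a vector bundle, in which $f(x_i)$ cuts out the subbundle $I|_{C'}$ of corank one. Every class on $I|_{C'}$ is pulled back from $C'$ (\cite{fu}, Proposition 1.9). It is therefore the image under $g_i$ of a class on $I_i|_{C'}$, and the latter extends to $I_i|_C$. Thus, modulo the image of $g_i$, every cycle over $C$ is equivalent to one over $C\setminus C'$. This proves the claim, and $J=A_*(I)$.

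The generic fiber of $I\to E$ is $Y^N\times Y^N$, and restriction to it is surjective on Chow groups. The part lying over $C_0$ is the union of $R\times Y^N$ and of the graphs of the permutations, which are irreducible of dimension $dN$. On the generic fiber, $g_i$ is the pull-back by $\iota_i\times{\rm id}$. This is composition with $\iota_{i*}$, by \cite{fu}, Proposition 16.1.1.
\fine

\begin{rmk}
\label{beta}
{\rm The cycle $\beta$ lifts to resolutions $R'$ of the components of $R$. Hence it factors through the pull-back maps $M(Y^N)\to M(R')(b)[2b]$, where $b\geq m$ is the codimension of the component. In particular, $\beta$ factors through an object of $D_m$. It also annihilates every cohomology class of type $(s,s')$ with $s>dN-m$.}
\end{rmk}

\section{The motive of a pair}
\label{main}

Fix a pair $(W,X)$, a partition $\lambda$ of $N$ and a large $m$. We keep the notation of $\S$\ref{defy}.

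\subsection{The generic hypersurface}

\begin{pr}
\label{generic}
If $(H_\lambda)$ holds for one very general member of $|L_m|$, then the generic pair $(P_K,Y)$ satisfies $(B_\lambda)$ in $DM(K)$.
\end{pr}
{\em Proof.} The given member defines an embedding $K\subset\C$, by means of which we take cohomology. The projection $Y\to W_K$ is surjective, so that $M(Y)\to M(W_K)$ has a section. Let $G$ be its kernel, a Chow motive. The kernel $G'$ of $M(P_K)\to M(W_K)$ lies in $D_1$, and the inclusion of $Y$ maps $G$ to $G'$. It follows that $T(P_K,Y)\equiv G[-d]$.

Set $G_\mu=e^{(d)}_\mu G^{\otimes|\mu|}$. Up to a shift, it is a sum of copies of $S_\mu(G[-d])$. By Lemma \ref{birational} and by induction on $|\lambda|$, we may assume that $G_\mu\in D_{c(\mu)}$ for $\mu\subsetneq\lambda$. We must show that $G_\lambda\in D_c$, where $c=c(\lambda)$. Write $q=dN$ and $e=e^{(d)}_\lambda$, and note that $c\leq N<m$.

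\medskip
{\em Step 1: a correspondence defined over $K$.} Choose a basis of $V(Y)_\C$ which begins with $p$ classes of type $(d,0)$, followed by $N$ classes of type $(d-1,1)$. This is possible by Lemma \ref{hodge}. A highest weight vector for this basis is a nonzero class
$$
v\in V_\lambda(Y)_\C\qquad\hbox{of type }(q-c,c).
$$
Let $(Z,\Gamma)$ be given by $(H_\lambda)$. The intersection form is nondegenerate on $V_\lambda(Y)$, which lies in the image of $\Gamma_*$. Hence $\Gamma^*v\neq0$. This class has type $(q-2c,0)$. Replace $Z$ by a component on which it is nonzero, and then by a smooth linear section. By the Lefschetz hyperplane theorem we may so arrange that $\dim Z=q-2c$, while keeping $\Gamma^*v\neq0$.

Spread $(Z,\Gamma)$ out over a smooth connected variety defined over $\overline K\subset\C$. The kernel of $\Gamma^*$ is constant in such a family. Specializing, we may assume that $(Z,\Gamma)$ is defined over a finite extension of $K$. Now regard $Z$ as a variety over $K$. Then $Z_\C$ is the disjoint union of the conjugates of the previous variety, and $\Gamma^*v$ is a nonzero holomorphic form of top degree on $Z_\C$. Define
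$$
\alpha=\Gamma\circ{}^t\Gamma:\ M(Y^N)\longrightarrow M(Z)(c)[2c]\longrightarrow M(Y^N).
$$
We have
$$
\int_{Y^N_\C}\alpha(v)\cdot\overline v=\pm\int_{Z_\C}\Gamma^*v\wedge\overline{\Gamma^*v}\neq0,
$$
so that $\alpha(v)\neq0$.

\medskip
{\em Step 2: its coefficient in the group algebra.} Write $\alpha=a+\beta+\sum\alpha_i\circ\iota_{i*}$ as in Proposition \ref{structure}. By the definition of the vanishing cohomology, $\iota_{i*}v=0$. By Remark \ref{beta}, $\beta(v)=0$. Therefore $a(v)\neq0$. Since $ev=v$, we conclude that $ae\neq0$ in $\Q[\Sigma_N]$.

\medskip
{\em Step 3: conclusion.} Call a morphism {\em divisible} if it factors through an object of $D_c$. The divisible morphisms form a two-sided ideal, which contains $\alpha$ and $\beta$.

By the branching rule, the inclusion $G_\lambda\to M(Y^N)$ factors through $\bigoplus_\mu G\otimes G_\mu$. Here $G$ is placed in the $i$-th factor, and $\mu$ runs over the partitions obtained by removing a box from $\lambda$. The restriction of $\iota_{i*}$ to $G_\lambda$ thus factors through $\bigoplus_\mu G'\otimes G_\mu$. This object lies in $D_c$, by the inductive hypothesis and (\ref{boxes}).

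It follows that $ae$ acts on the direct summand $G_\lambda$ of $M(Y^N)$ by a divisible morphism. The elements of $e\,\Q[\Sigma_N]$ with this property form a two-sided ideal, and the algebra $e\,\Q[\Sigma_N]$ is simple. By Step 2 the ideal contains $e$. So the identity of $G_\lambda$ is divisible, and $G_\lambda\in D_c$.
\fine

\subsection{A degeneration statement}

Let $f\in H^0(W,L)$ be an equation of $X$ and let $\xi_0,\dots,\xi_m$ be coordinates on $\pn m$. Set $f_0=f\,\xi_0\cdots\xi_m\in E$. Its divisor $Y_0$ has simple normal crossings, and
$$
P\setminus Y_0=U\times({\mathbb A}^1\setminus0)^m .
$$
Choose $f_1\in E$ with coefficients algebraically independent over the field generated by $k$ and by the coefficients of $f$. Let $Y_1$ be its divisor. Let $Y_t\subset P_{\C(t)}$ be defined by $f_0+tf_1$. The coefficients of this equation are algebraically independent over $k$. Hence $Y_t$ is a base change of the generic hypersurface.

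\begin{pr}
\label{degen}
$\Psi\,T(P_{\C(t)},Y_t)\equiv T(W,X)$.
\end{pr}
{\em Proof.} By Bertini's theorem, $Y_0+Y_1$ has simple normal crossings. Let $H_1,\dots,H_s$ be the components of $Y_0$. For $j=1,\dots,s$ in turn, blow up the intersection of the current strict transforms of $H_j$ and $Y_1$. Call the result $\widetilde P$.

Each center is a stratum of codimension two, so the total transform keeps simple normal crossings. The function $f_0/f_1$ has order zero along each exceptional divisor. Its divisor on $\widetilde P$ is therefore $\sum\widetilde H_j-\widetilde Y_1$, and the zeros are disjoint from the poles. Thus $t=-f_0/f_1$ is a morphism $\widetilde P\to\pn1$. It is a semistable model, with special fiber $\widetilde Y_0=\sum\widetilde H_j$, of a variety $\widetilde Y_t$ which maps birationally to $Y_t$.

The blow-ups are isomorphisms away from $Y_1$, and no stratum of $\widetilde Y_0$ lies over $Y_1$. Hence every intersection of the $\widetilde H_j$ maps birationally to the corresponding intersection of the $H_j$. By the Mayer-Vietoris triangles for closed coverings, $M(\widetilde Y_0)\equiv M(Y_0)$. Together with Lemma \ref{psi} this gives
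$$
\Psi M(Y_t)\equiv\Psi M(\widetilde Y_t)\equiv M(\widetilde Y_0)\equiv M(Y_0),
$$
compatibly with the maps to $M(P)$. We take the cones of these maps. Since $M^c({\mathbb A}^1\setminus0)=\Q(1)[2]\oplus\Q[1]$, we find
$$
\Psi M^c(P_{\C(t)}\setminus Y_t)\equiv M^c(U)\otimes M^c({\mathbb A}^1\setminus0)^{\otimes m}\equiv M^c(U)[m].
$$
It remains to shift by $-(n+m+1)$.
\fine

\subsection{The equivalence}

We can now prove the main theorem.

\begin{tm}
\label{maintm}
Let $W$ be a connected smooth projective variety, and let $L$ be a very ample line bundle with $h^0(K_W\otimes L)\geq1$. Let $\lambda$ be a partition of $N$. Assume that $(H_\lambda)$ holds for one very general member of $|L\boxtimes{\cal O}_{\pn m}(m+1)|$, for one large $m$. Then $(W,X)$ satisfies $(B_\lambda)$ for every smooth $X\in|L|$.
\end{tm}
{\em Proof.} By Proposition \ref{generic} and base change, $T(P_{\C(t)},Y_t)$ satisfies $(B_\lambda)$. By Lemma \ref{psi}, so does its image under $\Psi$. We conclude by Proposition \ref{degen} and Lemma \ref{birational}.
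\fine

\bigskip
The next proposition spells out what $(B_\lambda)$ says about cycles. It also provides the converse.

\begin{pr}
\label{cycles}
Assume that $(W,X)$ satisfies $(B_\lambda)$, with $|\lambda|=N$, and let $i<c(\lambda)$. Then:

(i) $e^{(n+1)}_\lambda A_i(U^N)=0$;

(ii) the push-forward $e^{(n)}_\lambda A_i(X^N)\to\bigoplus_jA_i(X^{j-1}\times W\times X^{N-j})$ is injective;

(iii) $(W,X)$ satisfies $(H_\lambda)$.
\end{pr}
{\em Proof.} The weight complex of $T(W,X)$ is $M(X)\to M(W)$, placed in degrees $n$ and $n+1$. Its $N$-th tensor power has the form
$$
M(X^N)\stackrel{\delta}{\longrightarrow}\bigoplus_jM(X^{j-1}\times W\times X^{N-j})\longrightarrow\cdots\longrightarrow M(W^N).
$$
The $\lambda$-isotypic part begins with $e^{(n)}_\lambda M(X^N)$ and ends with $e^{(n+1)}_\lambda M(W^N)$. By Lemma \ref{weight} it becomes exact after applying $A_i$. Exactness at the left end is (ii). Exactness at the right end is (i), by the localization sequence.

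By the same lemma, the identity of $e_\lambda^{(n)}M(X^N)$ equals $h\circ\delta+\Gamma\circ\Gamma'$, where the source of $\Gamma$ is a motive $M(Z)(c)[2c]$ with $c=c(\lambda)$. Since $\delta$ annihilates $V_\lambda(X)$, this space lies in the image of $\Gamma_*$. The same argument applies to every $\mu\subseteq\lambda$, whence (iii).
\fine

\begin{tm}
\label{equiv}
Fix $p\geq1$ and a partition $\lambda$. The following are equivalent:

(i) every pair of genus $p$ satisfies $(H_\lambda)$;

(ii) every pair of genus $p$ satisfies $(B_\lambda)$.

\noindent
Both follow from the generalized Hodge conjecture.
\end{tm}
{\em Proof.} The pair $(P,Y)$ has genus $p$, so (i) implies (ii) by Theorem \ref{maintm}. The converse is Proposition \ref{cycles}(iii). The last assertion is Remark \ref{ghc}.
\fine

\section{The Chow groups of the powers}
\label{chow}

\subsection{Zero-cycles}

Only columns are needed in this subsection. We say that {\em $(H)$ holds for $(W,L)$} if the hypothesis of Theorem \ref{maintm} is satisfied for $\lambda=1^{p+1}$. In other words, for one large $m$ and a very general $Y$, the space $\bigwedge^{p+1}V(Y)$ is swept out by a family of curves on $Y^{p+1}$.

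\begin{cor}
\label{zero}
Assume that $(H)$ holds for $(W,L)$. Let $X\in|L|$ be smooth and let $N>p$.

(i) The relation (\ref{voisin}) holds for all $z_1,\dots,z_N$ in the kernel of $A_0(X)\to A_0(W)$.

(ii) For all points $x_1,\dots,x_N$ of $U$,
$$
\sum_{\sigma\in\Sigma_N}\sgn(\sigma)^{n}\,[(x_{\sigma(1)},\dots,x_{\sigma(N)})]=0\quad\hbox{in }A_0(U^N).
$$

(iii) If $A_0(W)=\Q$ and $n\geq1$, then Voisin's conjecture holds for $X$.
\end{cor}
{\em Proof.} It is enough to treat $N=p+1$. Statements (i) and (ii) follow from Theorem \ref{maintm} and Proposition \ref{cycles}, since $c(1^{p+1})=1$. In case (iii) the kernel in (i) consists of all the zero-cycles of degree zero. Moreover $W$ has no holomorphic forms of positive degree, so that $p=p_g(X)$ by adjunction.
\fine

\bigskip
Case (iii) covers the smooth hypersurfaces of projective space with $p_g>0$. The remaining ones are Fano, and the conjecture is trivial for them. A general K3 surface of large degree is not an ample divisor in a smooth rationally connected threefold. It can, however, play the role of $W$.

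\begin{cor}
\label{k3}
Assume that $(H)$ holds for every K3 surface $S$ and every very ample line bundle on it. Then, on every projective K3 surface, $z\times z'=z'\times z$ for all zero-cycles $z,z'$ of degree zero.
\end{cor}
{\em Proof.} The relation is preserved by specialization, so we may assume that $S$ is general among the primitively polarized K3 surfaces of its degree. A general surface of degree $2$ is isogenous to one of degree $8$, and the two have the same Chow motive \cite{hu}. We may therefore assume that the degree is at least $4$. By \cite{ch}, a very ample linear system $|L|$ on $S$ then contains an irreducible nodal rational curve $X_0$. Let $g$ be its arithmetic genus, so that $p=g+1$.

Let $X_t$ be the generic member of a general pencil through $X_0$. An algebraic closure of $\C(t)$ is isomorphic to $\C$ over $k$. Hence Theorem \ref{maintm} applies over it, and by descent $T(S_{\C(t)},X_t)$ satisfies $(B_{1^{p+1}})$. After a base change of order two, $X_t$ has a semistable model mapping to $S$. Its special fiber $Z_0$ is a union of smooth rational curves, whose dual graph has first Betti number $g$. By Lemmas \ref{psi} and \ref{birational},
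$$
{\textstyle\bigwedge^{g+2}}\cone\big(M(Z_0)\to M(S)\big)\in D_1 .
$$

Let $Z'$ be the normalization of $Z_0$ and let $Z''$ be its set of nodes. The weight complex of the cone is $M(Z'')\to M(Z')\to M(S)$, in degrees $-2,-1,0$. The first map is given by the incidence matrix of the dual graph. Its kernel splits off, so that the complex is $\Q^g[2]\oplus C$, where $C$ still ends with $M(Z')\to M(S)$. The $(g+2)$-nd exterior power thus contains a shift of $\bigwedge^2C$ as a direct summand. By Lemma \ref{weight}, $A_0(\bigwedge^2C)$ is exact.

All the points of $X_0$ have the same class $o$ in $A_0(S)$. Exactness in degree zero gives
$$
z\times z'-z'\times z=o\times y-y\times o
$$
for some zero-cycle $y$. Projecting to the first factor, we get $y=\deg(y)\,o$. So the right hand side is zero.
\fine

\begin{cor}
\label{hook}
Assume that $(H)$ holds for all $(W,L)$ with $p\geq1$. Then for every smooth projective $W$ there are integers $a,b$ such that $e^{(0)}_\lambda A_0(W^{|\lambda|})=0$ whenever $\lambda_{a+1}>b$.
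\end{cor}
{\em Proof.} We may assume that $W$ is connected. Take a flag $W_0\subset W_1\subset\cdots\subset W$ of smooth sections by a sufficiently ample line bundle, with $\dim W_j=j$. Let $p_j$ be the genus of $(W_j,W_{j-1})$, and let $p_0$ be the cardinality of $W_0$. The motive $M(W)$ is a successive extension of the $M^c(W_j\setminus W_{j-1})$. In $D_0/D_1$, the $j$-th of these is annihilated by the exterior power of order $p_j+1$ if $j$ is even, and by the symmetric power of that order if $j$ is odd.

Let $a$ and $b$ be the sums of the $p_j$ over even and odd $j$, respectively. If $\lambda_{a+1}>b$, then $S_\lambda$ annihilates a super vector space of dimension $(a|b)$; see \cite{de}, $\S1$. Every graded piece in the filtration of $\S$\ref{schur} then lies in $D_1$. Hence $S_\lambda M(W)\in D_1$, and Lemma \ref{weight} applies.
\fine

\subsection{Hilbert schemes}

Let $(W,X)$ be a pair with $n=2$ and $A_0(W)=\Q$, for example a smooth surface of degree at least four in $\pn3$. Write $M(X)=\Q\oplus\widetilde M(X)$. By the decomposition of the diagonal \cite{bs}, $M(W)\equiv\Q$. Therefore $T(W,X)\equiv\widetilde M(X)[-2]$.

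For a partition $\nu=1^{a_1}\cdots r^{a_r}$ of $r$, let $l(\nu)$ be its length. Let $\kappa(\nu,\lambda)$ be the sum of the Kostka numbers $K_{\lambda,(b_1,\dots,b_r)}$ over all sequences with $0\leq b_i\leq a_i$ and $\sum b_i=|\lambda|$.

\begin{cor}
\label{hilb}
Assume the hypothesis of Theorem \ref{maintm} for all $\lambda$ with $|\lambda|\leq r$. Then
$$
A_i(X^{[r]})\simeq\bigoplus_{\nu}\ \bigoplus_{\lambda:\ c(\lambda)\leq i-r+l(\nu)}A_{i-r+l(\nu)}\big(S_\lambda\widetilde M(X)\big)^{\oplus\kappa(\nu,\lambda)} .
$$
\end{cor}
{\em Proof.} By \cite{dm}, $A_i(X^{[r]})$ is the sum of the groups $A_{i-r+l(\nu)}(X^{(a_1)}\times\cdots\times X^{(a_r)})$. By Young's rule, the motive of this product is $\bigoplus_\lambda S_\lambda\widetilde M(X)^{\oplus\kappa(\nu,\lambda)}$. By Theorem \ref{maintm} and Lemma \ref{birational}, $S_\lambda\widetilde M(X)\in D_{c(\lambda)}$. The omitted terms vanish by Lemma \ref{weight}.
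\fine

\begin{rmk}
{\rm The number $c(\lambda)$ is exactly the Hodge coniveau of $S_\lambda\widetilde M(X)$ if $\lambda$ has at most $s=p_g(X)+h^{1,1}(X)$ rows. A partition with $\kappa(\nu,\lambda)\neq0$ has at most as many rows as $\nu$ has distinct parts. Hence, for $r<(s+1)(s+2)/2$, the divisibility obtained for every summand of $M(X^{[r]})$ above is the largest that Hodge theory allows. Voisin's relation first appears for $\nu=(p+1,p,\dots,1)$. It is then a relation among cycles of dimension $p(p+1)/2$ on $X^{[(p+1)(p+2)/2]}$.}
\end{rmk}

\end{document}
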